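\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qq}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{construction}[thm]{Construction}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
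\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}

\begin{document}

\title{Rigid varieties with prescribed Hodge asymmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the construction problem for the Hodge numbers of smooth proper rigid
varieties over a $p$-adic field in each single degree. We also show that the
differences $h^{i,j}-h^{j,i}$ can be prescribed simultaneously in any finite
range of degrees. In both problems the only constraint is the inequality
$h^{0,1}\geq h^{1,0}$ of Hansen and Li, which needs no assumption on the
reduction.
\end{abstract}

\maketitle

\section{Introduction}

Fix a complete discretely valued field $K$ of characteristic $0$ whose residue
field $\kappa$ is perfect of characteristic $p$. By a \emph{rigid variety} we
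mean a smooth, proper, geometrically connected rigid space over $K$. We write
$h^{i,j}(X)=\dim_K H^j(X,\Omega^i_X)$ and call $i+j$ the \emph{degree} of this
Hodge number. Our aim is to determine in exactly which ways the symmetry
$h^{i,j}=h^{j,i}$ can fail.

For complex projective manifolds the symmetry always holds, and
Schreieder~\cite{Schreieder} realized every symmetric list of Hodge numbers in a
given degree, subject to a lower bound on the middle entry when the degree is
even. For a rigid variety with a strictly semistable formal model, Hansen and
Li~\cite{HansenLi} proved that $h^{0,1}\geq h^{1,0}$, and identified the
difference with the virtual torus rank of the Picard variety. In higher degrees,
Achinger~\cite{Achinger} proved symmetry under various hypotheses on the
reduction, while Petrov~\cite{Petrov} showed that it can fail in every degree
$\geq3$, even with smooth projective reduction. Petrov also showed that good
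reduction forces $\sum_{i+j=k}(i-j)h^{i,j}=0$ for all $k$. It is natural to ask
what replaces the Hansen--Li inequality in higher degrees for general rigid
varieties. Our answer is the following.

\begin{thm}[Main Theorem]\label{main}
\leavevmode
\begin{enumerate}
\item Every rigid variety satisfies $h^{0,1}\geq h^{1,0}$.
\item Let $k\geq2$, and let $(a^{i,j})_{i+j=k}$ be arbitrary non-negative
integers. There is a rigid variety $X$ with
\[
h^{i,j}(X)=a^{i,j}\qquad (i+j=k),
\]
whose only non-zero Hodge numbers of degree $<k$ are $h^{0,0}=h^{0,1}=1$.
\item Let $N\geq1$, and let $(a^{i,j})_{1\leq i+j\leq N}$ be non-negative
integers with $a^{0,1}\geq a^{1,0}$. There are a rigid variety $X$ and integers
$c_1=0,c_2,\dots,c_N$ with
\[
h^{i,j}(X)=a^{i,j}+c_{i+j}\qquad(1\leq i+j\leq N).
\]
The $c_k$ can be chosen divisible by any given positive integer.
\end{enumerate}
\end{thm}

Thus the set of possible lists of Hodge numbers is known exactly in each degree.
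Parts (1) and (3) also describe the failure of Hodge symmetry across degrees.

\begin{cor}\label{defects}
Let $\delta^{i,j}$ be integers, indexed by $0\leq i<j$ with $i+j\leq N$. There is
a rigid variety $X$ with $h^{i,j}(X)-h^{j,i}(X)=\delta^{i,j}$ for all these
$(i,j)$ if and only if $\delta^{0,1}\geq0$.
\end{cor}

\begin{rmk}
\leavevmode
\begin{enumerate}
\item By part (2), no Hodge number of degree $k\geq2$ is bounded by any function
of the other Hodge numbers of degree $\leq k$. By part (3), the Hodge numbers of
degrees $1,\dots,N$ take all values modulo any positive integer. The latter is a
dimension-free rigid counterpart of the theorem of
Paulsen--Schreieder~\cite{PS}.
\item The proof of (1) is modelled on Hartl and L\"utkebohmert's analysis of the
Picard variety~\cite{HL}, with Hartl's semistable \'etale covers in place of a
semistable model. The main work lies in (2) and (3).
\item Our examples are defined over $\Q_p$. They draw on several known
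constructions: rigid spaces attached to integral affine manifolds~\cite{KS},
affine structures on nilmanifolds~\cite{FGH}, automorphisms of nilmanifolds given
by algebraic units as in the Borel--Smale examples~\cite{Smale}, and
Godeaux--Serre varieties~\cite{Serre}, which Petrov also uses. The new
ingredients are nilpotent algebras whose cohomology in one weight is a single
class of prescribed Hodge type, and a group of automorphisms which retains that
class exactly once.
\end{enumerate}
\end{rmk}

We do not determine which full Hodge diamonds occur, and the dimension of our
examples grows with the $a^{i,j}$. The following remains unanswered.

\begin{qq}
Is $h^{2,0}(X)-h^{0,2}(X)$ bounded above in terms of $\dim X$?
\end{qq}

\section{Preliminaries}

Here we collect the main results to be quoted. Let $C$ be the completion of an
algebraic closure $\overline K$, and let $G_K$ be the absolute Galois group. For a
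rigid space $S$, let $\Pic(\overline S)$ be the colimit of $\Pic(S_{K'})$ over
finite extensions $K'/K$. We use the same notation for formal $\cO_K$-schemes.

\begin{thm}\label{cohomology}
\leavevmode
\begin{enumerate}
\item \textup{(\cite{Scholze})} For a rigid variety $X$, the groups
$H^m_\et(X_C,\Z_p)$ are finitely generated, and there are $G_K$-equivariant
isomorphisms
\[
H^m_\et(X_C,\Q_p)\otimes C\cong\bigoplus_{i+j=m}H^j(X,\Omega^i_X)\otimes_K C(-i).
\]
\item \textup{(\cite[Theorem 3.8.1]{Huber})} A $C$-scheme of finite type and its
analytification have the same \'etale cohomology with coefficients in $\Z/p^n$.
\item \textup{(Nomizu, van Est; see~\cite[Chapter VII]{Rag})} Let $\Gamma$ be a
lattice in a real unipotent group with Lie algebra $\mathfrak n$. For every
algebraic representation $V$ of that group, there is a natural isomorphism
$H^*(\mathfrak n,V)\cong H^*(\Gamma,V)$.
\end{enumerate}
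\end{thm}

By (1), the Kummer sequence and~\cite[\S3.7]{dJvdP}, the Tate module
$T_p\Pic(\overline X)$ is free of rank $h^{1,0}(X)+h^{0,1}(X)$.

\begin{thm}\label{models}
Let $S$ be a smooth, quasi-compact, separated rigid space over $K$.
\begin{enumerate}
\item \textup{(\cite[Theorem 1.4]{Hartl})} After a finite extension of $K$, there
is an \'etale surjection $U\to S$, where $U$ is quasi-compact and has a strictly
semistable formal model.
\item \textup{(\cite[\S\S4--5]{BL})} A formal model of a flat quasi-compact
morphism to $S$ becomes flat after an admissible blow-up of the target and
passage to the strict transform.
\item \textup{(\cite{BLR4})} After a finite extension of $K$, the normalization of
a given formal model of $S$ has geometrically reduced special fiber.
\item \textup{(\cite{Lut})} If $S$ is proper, so are its formal models.
\end{enumerate}
\end{thm}

\section{Line bundles and the inequality in degree one}

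In this section we prove Theorem~\ref{main}(1). Extending $K$ does not affect
Hodge numbers, so we take $\kappa$ algebraically closed and make finite
extensions freely.

A \emph{reduced model} is a quasi-compact separated admissible formal
$\cO_K$-scheme $\cS$ with smooth generic fiber $S$ and reduced special fiber. If
$\Spf R$ is open in $\cS$, then $R$ is normal and is the ring of power-bounded
elements of $R[1/p]$. Let $\Div(\cS)$ be the colimit over finite $K'/K$ of the
groups of vertical Cartier divisors on $\cS_{\cO_{K'}}$. Such a divisor is
determined by its multiplicities, so $\Div(\cS)$ is torsion-free. The divisors of
locally constant functions form a divisible subgroup $\Q^{\pi_0(\cS)}$. Hence
\[
\Lambda(\cS)=\Div(\cS)/\Q^{\pi_0(\cS)}
\]
is torsion-free as well.

Call an affine formal scheme $\cU$ \emph{small} if it is \'etale over
\[
\Spf\cO_K\langle T_0,\dots,T_m\rangle/(T_0\cdots T_r-\pi),\qquad 0<|\pi|<1,
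\]
and all intersections of the divisors $E_j=\{T_j=0\}\subset\cU_\kappa$,
$0\leq j\leq r$, are non-empty and irreducible. Smallness survives finite
extension of $K$, and strictly semistable formal schemes are covered by small
opens.

\begin{lemm}\label{small}
If $\cU=\Spf R$ is small, then $\Lambda(\cU)$ is generated by the $\dv T_j$, and
$\Pic(\overline\cU)\to\Pic(\overline U)$ is surjective.
\end{lemm}

\begin{proof}
It is enough to treat divisors and line bundles defined over $K$. Rescaling
$T_0$, assume $\pi=\varpi^e$ for a uniformizer $\varpi$. Let $z$ be a closed point
and $J=\{j:z\in E_j\}$. After multiplying one $T_j$ by a unit, the completed local
ring $B_0$ at $z$ is the degree zero part of the regular local ring
\[
B=\cO_K[[(t_j)_{j\in J},s_1,\dots,s_l]]\Big/\Big(\prod t_j-\varpi\Big),
\qquad T_j=t_j^e,
\]
graded by $(\Z/e)^J$ modulo the diagonal. We deduce two facts.

(a) \emph{Any Weil divisor on $\Spec R$ becomes Cartier at $z$ after subtracting
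some $\sum_{j\in J}m_jE_j$.} Indeed, if $I\subset B_0$ is a divisorial ideal, the
reflexive hull of $IB$ is homogeneous and principal. As $B$ is local, it has a
homogeneous generator. A suitable monomial multiple of this generator lies in
$B_0$. It generates $I[1/p]$, because $B[1/p]$ is free over $B_0[1/p]$.

(b) \emph{The divisor $\sum_{j\in J}m_jE_j$ is Cartier at $z$ if and only if the
$m_j$ are congruent to each other modulo $e$.} Sufficiency follows from
$\dv\varpi=\sum E_j$ and $\dv T_j=eE_j$. Conversely, a local equation has the form
$u\prod t_j^{m_j}$ with $u\in B^\times$ homogeneous, and homogeneous units have
degree zero.

Choose a closed point $z_0\in\bigcap_j E_j$. Fact (b) at $z_0$ gives the first
assertion. By (a), a line bundle on $U$ extends to a Weil divisor $W$ which is
Cartier at $z_0$. Given $z$, choose $m_j$ for $W$ as in (a). The irreducible set
$\bigcap_{j\in J}E_j$ contains both $z$ and $z_0$. It therefore contains a closed
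point, lying on no other $E_j$, at which both $W$ and $W-\sum m_jE_j$ are Cartier.
By (b) the $m_j$ are congruent, so $W$ is Cartier at $z$.
\end{proof}

\begin{lemm}\label{fg}
For a reduced model $\cS$, the group $\Lambda(\cS)$ is finitely generated.
\end{lemm}

\begin{proof}
Apply Theorem~\ref{models}(1) to the members of an affine cover of $\cS$. We get
finitely many small $\cU_i$ and maps $\cU_i\to\cS$ which form an \'etale cover on
generic fibers. Suppose $D\in\Div(\cS)$ has trivial image in every
$\Lambda(\cU_i)$. Then the absolute value of its local equations is constant on
each member of an admissible open cover of $S$, hence on each connected
component. So $D\in\Q^{\pi_0(\cS)}$. Thus $\Lambda(\cS)$ embeds in
$\bigoplus\Lambda(\cU_i)$.
\end{proof}

\begin{lemm}\label{norm}
After a finite extension of $K$, a rigid variety $X$ has a reduced model $\cX$, an
affine \'etale cover $\cV\to\cX$ and an integer $d\geq1$ with the following
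property: for every $L\in\Pic(\overline X)$, the pullback of $L^d$ to $V$ comes
from $\Pic(\overline\cV)$.
\end{lemm}

\begin{proof}
Take an \'etale cover $U\to X$ such that $U$ has a model $\cU$ which is a finite
disjoint union of small formal schemes. By Theorem~\ref{models}(2) and (3), there
are a reduced model $\cX$ of $X$ and a model $\mathcal Y$ of $U$ which maps to
$\cU$ and is flat over $\cX$. The map $\mathcal Y\to\cX$ is surjective, and it is
quasi-finite for dimension reasons. Hence there is a finite affine \'etale
covering family $\{\cV_i\to\cX\}$ such that $\mathcal Y\times_\cX\cV_i$ has an open
part which is finite locally free of degree $d_i>0$ over $\cV_i$. Extend $L|_U$ to
$\cU$ by Lemma~\ref{small}, pull back, and take the norm to $\cV_i$. This extends
$L^{d_i}$. Put $\cV=\coprod\cV_i$ and $d=\prod d_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
Take $\cX,\cV,d$ as in Lemma~\ref{norm}, and let $\cV_\bullet$ be the \v Cech
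nerve of $\cV\to\cX$. Its terms are reduced models. The group
$H=\check H^1(\cV/\cX,\Z)$ is free of finite rank $t$. Put
$T=T_p\Pic(\overline X)$ and $T'=T_p\Pic(\overline\cX)$. The kernel of
$\Pic(\overline\cX)\to\Pic(\overline X)$ is the torsion-free group
$\Lambda(\cX)$, so this map is injective on torsion and $T'\subset T$. Since
$\rk T=h^{1,0}+h^{0,1}$, it suffices to prove
\[
\rk T\leq\rk T'+t\qquad\text{and}\qquad\rk T'\leq2h^{0,1}-t .
\]

Step 1: the first inequality. Given $L\in\Pic(\overline X)[p^n]$, choose a
trivialization of $L^{p^n}$ and an extension $\cL$ of $L^d$ to $\cV$. The
trivialization identifies $\cL^{p^n}$ with $\cO(D)$ for some $D\in\Div(\cV)$. The
class of $D$ in $\Lambda(\cV)/p^n$ is independent of the choices, and its two
pullbacks to $\Lambda(\cV_1)/p^n$ agree. By Lemma~\ref{fg}, in the limit we obtain
\[
\rho\colon T\to\Lambda'\otimes\Z_p,\qquad
\Lambda'=\ker\big(\Lambda(\cV)\to\Lambda(\cV_1)\big).
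\]
Vertical Cartier divisors satisfy \'etale descent. So the exact sequence of
complexes $0\to\Q^{\pi_0(\cV_\bullet)}\to\Div(\cV_\bullet)\to
\Lambda(\cV_\bullet)\to0$ gives an exact sequence
\[
0\to\Lambda(\cX)\to\Lambda'\to H\otimes\Q.
\]
Hence $\rho^{-1}(\Lambda(\cX)\otimes\Z_p)$ has corank at most $t$ in $T$. Let
$\xi=(L_n)$ lie in this submodule. We show that $d\xi\in T'$.

Choose $D_n\in\Div(\cX)$ congruent to $\rho(\xi)$ modulo $p^n$. The extension
$\cL_n$ of $L_n^d$ to $\cV$ can then be chosen with $\cL_n^{p^n}=\cO(D_n)$. Its two
pullbacks to $\cV_1$ coincide, as $\Div(\cV_1)$ is torsion-free. So $\cL_n$
descends to $\cX$, and the degree of $\cO(D_n)$ on any proper curve in
$\cX_\kappa$ is divisible by $p^n$.

These degrees detect non-zero elements of $\Lambda(\cX)$. Indeed, such an element
is represented by an effective divisor whose support contains some, but not all,
components of the connected proper scheme $\cX_\kappa$. It has positive degree on
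an integral curve which meets the support without lying in it. As $\Lambda(\cX)$
is finitely generated, finitely many curves suffice, so degrees also detect
non-zero elements of $\Lambda(\cX)\otimes\Z_p$. Thus $\rho(\xi)=0$. We may now
take $D_n=0$, and the $\cL_n$ show that $d\xi\in T'$.

Step 2: the second inequality. The identity components of the Picard schemes of
$\cX\otimes\cO_K/p^m$ exist by~\cite[8.2/3 and 8.3/1]{BLR}. They form a formal
group scheme topologically of finite type over $\cO_K$. Let $\cG$ be its flat
closed subgroup defined by the ideal of $p$-power torsion. The Lie algebra of the
generic fiber of $\cG$ is $H^1(X,\cO_X)$, so $\dim\cG_\kappa\leq h^{0,1}$. The
N\'eron--Severi group of $\cX_\kappa$ is finitely
generated~\cite[XIII, 5.1]{SGA6}, so $T'=T_p\cG(\cO_{\overline K})$.

Raising a unit to the power of an integral cocycle defines a homomorphism from
the formal torus $H\otimes\Gm$ to $\cG$. For a prime $\ell\neq p$, it induces the
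injection
\[
H\otimes\mu_\ell\to H^1_\et(\cX_\kappa,\mu_\ell)=\Pic(\cX_\kappa)[\ell].
\]
Therefore $\cG_\kappa$ contains a torus of dimension $t$.

Let $\cG_n\subset\cG$ be the closure of the Galois-stable subgroup $T'/p^nT'$. It
is a finite flat group scheme. We now use Tate's
argument~\cite[proof of Proposition 12]{Tate}. Multiplication by $p$ gives maps
$\cG_{n+2}/\cG_{n+1}\to\cG_{n+1}/\cG_n$ which are generic isomorphisms. They are
isomorphisms for $n\geq n_0$, because an increasing chain of orders in an \'etale
$K$-algebra stabilizes. Hence $(\cG_{n_0+n}/\cG_{n_0})_n$ is a $p$-divisible group
of height $\rk T'$.

Its special fiber lies in the algebraic group
$Q=\cG_\kappa/(\cG_{n_0})_\kappa$, and therefore in the stable image $Q'=p^mQ$,
$m\gg0$. The group $Q'$ is smooth, being a quotient of $Q$ by a subgroup
containing a high Frobenius kernel. Multiplication by $p$ on it is surjective, so
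its identity component is semi-abelian and has index prime to $p$. It contains a
torus of dimension $t$. Thus $Q'[p^\infty]$ has height at most
$2\dim Q'-t\leq2h^{0,1}-t$, as required.
\end{proof}

\section{Left-symmetric algebras}\label{algebras}

An \emph{algebra} will mean a finite-dimensional $\Q$-vector space $A$ with a
bilinear product whose left multiplications satisfy $L_{ab-ba}=[L_a,L_b]$. We
require $A$ to be graded by a lattice $\Xi$, and some linear form on $\Xi$ to be
positive on all weights of $A$. The commutator defines a nilpotent Lie algebra
$\mathfrak n$, which acts on $A$ through $L$. Put
\[
H^{i,j}(A)=H^j(\mathfrak n,\textstyle\bigwedge^iA^\vee).
\]

Choose a homogeneous basis, with $fg=\sum_e c^e_{fg}\,e$. Then
$H(A)=\bigoplus H^{i,j}(A)$ is the cohomology of the exterior algebra on
generators $x_e$ of bidegree $(1,0)$ and $y_e$ of bidegree $(0,1)$, with
differential given, up to an overall sign, by
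\[
dx_e=\sum c^e_{fg}\,y_fx_g,\qquad dy_e=\sum c^e_{fg}\,y_fy_g .
\]
We give $x_e$ and $y_e$ the weight of $e$, and write $H(A)_\chi$ for the part of
weight $\chi$. The word \emph{degree} refers to $i+j$.

The identity $L_{ab-ba}=[L_a,L_b]$ is equivalent to $d^2x_e=0$ for all $e$. We
shall therefore define algebras by listing the non-zero $dx_e$. One obtains $dy_e$
from $dx_e$ by replacing $x$ with $y$. Note that
$H(A\oplus A')=H(A)\otimes H(A')$.

\begin{defn}
Let $k=i+j>0$. A \emph{block of type $(i,j)$} is an algebra $A$ together with a
weight $\omega=2\nu$, where $\nu\in\Xi$ is primitive, such that:
\begin{enumerate}
\item[(B1)] $H(A)_\omega$ is one-dimensional, of bidegree $(i,j)$;
\item[(B2)] for integers $m\geq2$, the space $H(A)_{m\omega}$ vanishes in degrees
$\leq k$;
\item[(B3)] if a non-empty finite family of non-zero homogeneous classes of
positive degree has total weight in $\Q\omega$, then the sum of their degrees is
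$>k/2$.
\end{enumerate}
\end{defn}

\begin{lemm}\label{basic}
There are blocks of types $(0,1)$, $(2,0)$ and $(3,0)$.
\end{lemm}

\begin{proof}
\emph{Type $(0,1)$.} Take a basis $r,s$ of weights $1,2\in\Z$, with $\omega=2$ and
$dx_s=y_rx_r$. The cochains of weight $\omega$ are spanned by $x_s,y_s,y_rx_r$, so
$H(A)_\omega=\Q y_s$. Conditions (B2) and (B3) are immediate.

\smallskip
\emph{Type $(2,0)$.} Take a basis $r,s,a,b,c$ of weights
$(0,1),(0,2),(1,0),(1,2),(2,2)$ in $\Z^2$. Put $\omega=(2,2)$ and
\[
dx_s=y_rx_r,\qquad dx_b=y_sx_a,\qquad dx_c=y_ax_b-y_bx_a .
\]
We have $dy_s=0$ and $d(y_ax_b)=d(y_bx_a)=y_sy_ax_a$, so $d^2=0$. In weight
$\omega$, the complex is the sum of the line spanned by the cocycle $x_ax_b$ and
the three acyclic complexes
\[
\langle y_c\rangle\to\langle y_ay_b\rangle,\quad
\langle x_c\rangle\to\langle y_ax_b,y_bx_a\rangle\to\langle y_sy_ax_a\rangle,\quad
\langle x_sy_ax_a\rangle\to\langle y_rx_ry_ax_a\rangle .
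\]
This proves (B1). The only monomial of degree $\leq2$ and weight $m\omega$ with
$m\geq2$ is $x_cy_c$, which is not closed. This proves (B2). The only basis vector
with weight in $\Q\omega$ is $c$. By (B1), no non-zero class of degree one has
weight in $\Q\omega$, and (B3) follows.

\smallskip
\emph{Type $(3,0)$.} Take a basis $r,s,a_l,b_l,c,c'$, where $l\in\Z/3$. The weights
of $r,s,a_1,a_2,a_3$ are
\[
(0,1,0),\quad(0,2,0),\quad(1,0,0),\quad(0,0,1),\quad(1,2,-1)\quad\text{in }\Z^3.
\]
The last three are linearly independent, and their sum is $\omega=(2,2,0)$. The
weight of $b_l$ is $\omega$ minus that of $a_l$, and $c,c'$ have weight $\omega$.
The linear form with coefficients $(2,1,2)$, which we call \emph{length}, takes
the values $1,2,2,4,6,6$ on $r,s,a_l,b_l,c,c'$.

Write $x_l,y_l$ for the generators attached to $a_l$, and $u_l,v_l$ for
$x_{b_l},y_{b_l}$. Put $\eta_l=y_lu_l+v_{l-1}x_{l-1}$ and $\theta_l=y_lv_l$. Define
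\begin{gather*}
dx_s=y_rx_r,\qquad du_1=y_2x_3+y_sx_1,\qquad du_2=y_3x_1,\qquad du_3=y_1x_2,\\
dx_c=\eta_1-\eta_2,\qquad dx_{c'}=\eta_3 .
\end{gather*}
One computes $d\eta_1=d\eta_2=y_sy_1x_1$ and $d\eta_3=0$, so $d^2=0$. Also
$dy_c=2\theta_1-\theta_2-\theta_3$ and $dy_{c'}=\theta_3-\theta_2$.

In weight $\omega$, the complex is the sum of $\Q\,x_1x_2x_3$ and the complexes
\begin{align*}
\langle y_c,y_{c'}\rangle&\to\langle\theta_l\rangle\to\langle y_1y_2y_3\rangle,\\
\langle x_c,x_{c'}\rangle&\to\langle y_lu_l,\ v_lx_l\rangle\to
 \langle y_{l+1}y_{l+2}x_l,\ y_sy_1x_1\rangle,\\
\langle u_lx_l\rangle&\to\langle y_{l+1}x_{l+2}x_l,\ x_sy_1x_1\rangle\to
 \langle y_rx_ry_1x_1\rangle .
\end{align*}
Their dimensions are $(2,3,1)$, $(2,6,4)$ and $(3,4,1)$. We have
$d\theta_l=-y_1y_2y_3$ and $d(u_lx_l)=y_{l+1}x_{l+2}x_l$, while
$d(v_lx_l)\equiv y_{l+1}y_{l+2}x_l$ modulo $d\eta_1$. So in each complex the first
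map is injective and the second is surjective. All three are acyclic, which proves
(B1). Condition (B3) follows as in the previous case.

For (B2), put
\[
Q=\langle x_c,y_c,x_{c'},y_{c'}\rangle,\quad
P_l=\langle x_l,y_l\rangle\cdot\langle u_l,v_l\rangle,\quad
P=\bigoplus P_l,\quad S=\prod_l\langle u_l,v_l\rangle .
\]
Comparing lengths and then weights, we find that the cochains of degree $\leq3$
with weight $m\omega$, $m\geq2$, are $\bigwedge^2Q$, $\bigwedge^3Q$ and
$Q\cdot P\oplus S$. Since $d\colon Q\to P$ is injective, $d$ is injective on
$\bigwedge^2Q$ and $\bigwedge^3Q$.

Let $\zeta+\beta$ be a cocycle, with $\zeta\in Q\cdot P$ and $\beta\in S$. The terms
of $d\zeta$ having a factor from $Q$ must vanish, so $\zeta\in Q\cdot dQ$ by (B1).
Then $d\zeta$ does not involve $y_s$. The terms of $d\beta$ involving $y_s$
determine $\beta$, so $\beta=0$. The antisymmetric tensors in
$Q\cdot dQ\cong Q\otimes Q$ are coboundaries. It therefore remains to see that
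multiplication is injective on $\Sym^2(dQ)$.

The space $dQ$ has the basis $\eta_1-\eta_2$, $\eta_3$,
$\gamma_2=\theta_1-\theta_3$, $\gamma_3=\theta_1-\theta_2$. Its projection to $P_2$
has kernel $\Q\gamma_2$, and its projection to $P_3$ has kernel $\Q\gamma_3$. If a
symmetric tensor has product zero, then looking at the component in
$P_2\cdot P_3\cong P_2\otimes P_3$ shows that it lies in
$\gamma_2\otimes dQ+dQ\otimes\gamma_3$. By symmetry it is a combination of
$\gamma_2\otimes\gamma_2$ and $\gamma_3\otimes\gamma_3$. But
$\gamma_2^2=-2\theta_1\theta_3$ and $\gamma_3^2=-2\theta_1\theta_2$ are linearly
independent, so the tensor is zero.
\end{proof}

\begin{prop}\label{blocks}
There is a block of type $(i,j)$ whenever $i+j\geq2$ and $(i,j)\neq(1,1)$.
\end{prop}

\begin{proof}
Call $(A,\omega)$ a \emph{weak block} if it satisfies the definition with $\geq$ in
place of $>$ in (B3). The one-dimensional algebra of weight $1$, with $\omega=2$,
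is a weak block of type $(1,1)$.

Let $(A,\omega)$ be a block and $(A',\omega')$ a weak block. We claim that
$(A\oplus A',\omega+\omega')$, graded by $\Xi\oplus\Xi'$, is a block whose type is
the sum of the two types. The K\"unneth formula gives (B1) and (B2). In (B3) we
may assume that the classes are pure tensors. Their total weight is
$\lambda(\omega+\omega')$, where $\lambda\neq0$ by positivity. Hence their factors
of positive degree in $H(A)$ and in $H(A')$ form non-empty families of total
weights $\lambda\omega$ and $\lambda\omega'$. Adding the two bounds proves the
claim.

Finally, each $(i,j)$ in the statement is a sum of copies of $(0,1)$, $(2,0)$,
$(3,0)$ and $(1,1)$ in which at least one of the first three occurs.
\end{proof}

\section{Proof of the Main Theorem}

It remains to prove parts (2) and (3). Fix $k\geq2$ and a finite family of blocks
$(A_\alpha,\omega_\alpha=2\nu_\alpha)$ whose types $(i_\alpha,j_\alpha)$ have degree
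$k$. Let $A=\bigoplus A_\alpha$, graded by $\Xi=\bigoplus\Xi_\alpha$, and put
$R=\sum_\alpha x^{i_\alpha}y^{j_\alpha}\in\Z[x,y]$. The symbol $\equiv$ will denote
equality of power series in $x,y$ modulo terms of degree $>k$.

\begin{construction}\label{units}
Choose $n>\max(k,2\rk\Xi+2)$ and a Galois extension $F/\Q$ with group $S_n$. The
subfield $F_1$ fixed by the stabilizer of $1$ has degree $n$, so its unit group
has rank at least $\rk\Xi$. Choose a homomorphism
$\epsilon_1\colon\Xi\to\cO_{F_1}^\times$ with torsion-free image and with kernel
$\bigoplus\Z\nu_\alpha$. Define $\epsilon_1,\dots,\epsilon_n$ by
$\epsilon_{\sigma(1)}=\sigma\circ\epsilon_1$. Choose also a character
$\epsilon_0\colon\Xi\to\{\pm1\}$ with $\epsilon_0(\nu_\alpha)=-1$ for all $\alpha$.

Regard $A_F=A\otimes F$ as an algebra over $\Q$. Let the $l$-th basis vector of
$\Z^n$ act on its weight $\chi$ part by $\epsilon_l(\chi)$. Let
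$G=S_n\times\{\pm1\}$ act on it, with $S_n$ acting on $F$ and $-1$ acting in weight
$\chi$ by $\epsilon_0(\chi)$. Then $\Z^n\rtimes G$ acts by algebra automorphisms.
We treat two cases together:
\[
\text{(I)}\quad\Theta=\Z^n,\qquad\qquad
\text{(II)}\quad\Theta=\{(m_l)\in\Z^n:\textstyle\sum m_l=0\}.
\]
In both, put $\Pi=\Theta\rtimes G$.
\end{construction}

\begin{lemm}\label{invariants}
The invariants of $\Theta\times\{\pm1\}$ in $H(A_F)$ vanish in degrees
$1,\dots,k-1$. In degree $k$ they consist of one regular representation of $S_n$
for each $\alpha$, in bidegree $(i_\alpha,j_\alpha)$.
\end{lemm}

\begin{proof}
After extending scalars to $F$, we have
\[
H(A_F)\otimes F=\bigotimes_{\sigma\in S_n}\bigotimes_\alpha
\big(H(A_\alpha)\otimes F\big),
\]
and $S_n$ permutes the indices $\sigma$ simply transitively. This space has a
basis of eigenvectors $\xi=\bigotimes\xi_{\sigma,\alpha}$, with each
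$\xi_{\sigma,\alpha}$ homogeneous of some weight $\chi_{\sigma,\alpha}$. The $l$-th
basis vector of $\Z^n$ acts on $\xi$ by the inverse of
\[
\lambda_l=\prod_{m=1}^n\epsilon_m(\psi_{l,m}),\qquad
\psi_{l,m}=\sum_{\sigma(l)=m}\ \sum_\alpha\chi_{\sigma,\alpha}.
\]
Suppose that $\xi$ is invariant and has degree between $1$ and $k$. Then the
$\lambda_l$ are all equal. Their product is the norm of a unit of $F_1$, so they
are roots of unity.

Fix $l$, and let $w_m$ be the image of $\epsilon_m(\psi_{l,m})$ in
$\cO_F^\times\otimes\Q$, written additively. Then $\sum w_m=0$, and $w_m$ is fixed
by the stabilizer of $m$. At most $k<n$ of the $\chi_{\sigma,\alpha}$ are non-zero,
so $w_{m_0}=0$ for some $m_0$. For $m\neq m_0$, the transposition $(m\ m_0)$ fixes
every term of the sum other than $w_m$, and hence fixes $w_m$ too. So $w_m$ is
fixed by $S_n$, which forces $w_m=0$. By the choice of $\epsilon_1$, we conclude
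that
\begin{equation}\label{partial}
\sum_{\sigma(l)=m}\chi_{\sigma,\alpha}\in\Z\nu_\alpha
\qquad\text{for all }l,m,\alpha.
\end{equation}

Suppose two distinct factors $\xi_{\sigma,\alpha}$ and $\xi_{\sigma',\alpha'}$ have
positive degree. Choose $l$ with $(\sigma(l),\alpha)\neq(\sigma'(l),\alpha')$. The
two factors then belong to two disjoint families of the form occurring
in~\eqref{partial}. By (B3) each family has total degree $>k/2$, which is
impossible.

So exactly one factor has positive degree. Its weight is a positive multiple of
$\nu_\alpha$ by~\eqref{partial}, and an even multiple by invariance under $-1$. By
(B1) and (B2), this factor generates $H(A_\alpha)_{\omega_\alpha}\otimes F$.
Conversely, these generators are invariant, and there is one for each pair
$(\sigma,\alpha)$.
\end{proof}

Let $M\subset A_F$ be the $\cO_F$-span of a homogeneous basis of $A$. It is a
$\Pi$-stable lattice. Sending $a\in A_F$ to the affine map $v\mapsto av+a$ embeds
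the Lie algebra of $A_F$ in that of the affine group of $A_F$. By positivity of
the grading, it exponentiates to a unipotent $\Q$-group $\mathbf U$. The orbit map
\[
a\mapsto\exp(a)\cdot0=a+\tfrac12aa+\cdots
\]
is a unitriangular polynomial map. Hence $\mathbf U(\R)$ acts simply transitively
on $M_\R$. The arithmetic subgroup
\[
\Gamma=\mathbf U(\Q)\cap\big(M\rtimes\GL(M)\big)
\]
is a cocompact lattice normalized by $\Pi$. Put $\Delta=\Gamma\rtimes\Pi$. It acts
on $M$ by affine maps, and on $M_\Q^\vee$ through their linear parts.

\begin{lemm}\label{group}
The series $\sum_{i,j}\dim H^j(\Delta,\bigwedge^iM_\Q^\vee)\,x^iy^j$ is
$\equiv1+y+R$ in case \textup{(I)}, and $\equiv1+R$ in case \textup{(II)}.
\end{lemm}

\begin{proof}
We may use real coefficients. The group $\Theta$ acts semisimply on $H(A_F)$. So by
Theorem~\ref{cohomology}(3), the Hochschild--Serre spectral sequence for
$\Gamma\subset\Delta$ has
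\[
E_2^{a,b}=\Big(\textstyle\bigwedge^a\Theta_\R^\vee\otimes
H^{i,b}(A_F)^{\Theta\times\{\pm1\}}\Big)^{S_n}.
\]
Positive exterior powers of the $(n-1)$-dimensional standard representation of
$S_n$ have no invariants. Hence the terms with $i=b=0$ contribute exactly $1+y$ in
case (I) and $1$ in case (II). By Lemma~\ref{invariants}, the terms with
$0<i+b<k$ vanish, and those with $i+b=k$ and $a=0$ contribute $R$. The only
possible target of a differential from the latter is $H^{k+1}(\Pi,\R)$, which is
zero.
\end{proof}

We now make $\Delta$ act freely on an algebraic variety.

\begin{construction}\label{space}
Let $E=\mathbb A^{2k+4}_K$. Let $G$ act on $E^n$, with $S_n$ permuting the factors
and $-1$ changing the signs of $k+2$ coordinates in each factor. On
$\PP=\PP(E)^n$, the locus where $G$ does not act freely has codimension at least
$k+2$. Let $W\subset\PP$ be the preimage of a general $(k+1)$-dimensional linear
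section of $\PP/G$ in some projective embedding. Then $G$ acts freely on $W$, and
$W$ is smooth by Bertini's theorem.

Let $\widetilde\PP=(E\setminus0)^n$ in case (I), and
$\widetilde\PP=(E\setminus0)^n/\Gm\subset\PP(E^n)$ in case (II). This is a torsor
over $\PP$ under $\Gm^n$ or $\Gm^n/\Gm$ respectively. Let $\widetilde W$ be its
restriction to $W$. Letting $(m_l)\in\Theta$ act by $(p^{m_l})$, we get an action
of $\Pi$, and so of $\Delta$, on $\widetilde W$.

The group $M\rtimes\GL(M)$ acts on the split torus $\mathbb T=M\otimes\Gm$, with
$v\in M$ translating by $v\otimes p$. So $\Delta$ acts on $\mathbb T$ as well. Put
\[
Y=\mathbb T\times\widetilde W,\qquad X=Y^\an/\Delta .
\]
\end{construction}

Write $h_X=\sum h^{i,j}(X)x^iy^j$ for the Hodge polynomial, and
$J=\sum_{e\geq0}(xy)^e$.

\begin{prop}\label{hodge}
The quotient $X$ is a rigid variety. It has $h_X\equiv1+y+R$ in case
\textup{(I)}, and $h_X\equiv J+R$ in case \textup{(II)}.
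\end{prop}

\begin{proof}
Step 1: existence and properness. The valuations of characters of $\mathbb T$ and
the logarithms of the sup norms on the copies of $E$ define a proper continuous
map from the Berkovich space of $Y$ to $M_\R\times\Theta_\R$. In case (II) we
identify $\Theta_\R$ with $\R^n/\R$ here. The map is equivariant for
$\Gamma\rtimes\Theta$, which acts on the target freely, properly and cocompactly.
So $Y^\an/(\Gamma\rtimes\Theta)$ exists by gluing. It is smooth, separated, compact
and without boundary, hence proper. It maps equivariantly to $W^\an$, so the finite
group $G$ acts freely on it. The quotient $X$ by this action exists
by~\cite[Theorem 1.2.2]{CT}, and is again smooth and proper.

Step 2: the cohomology of $Y$. All cohomology is now geometric \'etale cohomology.
The smooth variety $\PP\setminus W$ is a union of $\dim\PP-k-1$ affine opens. By
Artin vanishing and duality, $H^m(\PP,W)=0$ for $m\leq k+1$. By the Leray spectral
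sequence, the same holds for the pair $(\widetilde\PP,\widetilde W)$. The
complement of $\widetilde\PP$ in $E^n$, respectively $\PP(E^n)$, has codimension
$2k+4$. Hence for $m\leq k$ we have, compatibly with $\Delta\times G_K$,
\[
H^m(Y_C,\Q_p)=\bigoplus_{i+2e=m}\textstyle\bigwedge^iM^\vee\otimes\Q_p(-i-e),
\]
where only $e=0$ is allowed in case (I). In case (II), the summand indexed by $e$
is obtained from $H^i(\mathbb T_C,\Q_p)$ by multiplying with $c_1(\cO(1))^e$. In
particular $Y$, and so $X$, is geometrically connected.

Step 3: descent to $X$. A similar descent is used for Kodaira surfaces
in~\cite{PZ}. Since $\Delta$ is virtually polycyclic, its trivial module has a
resolution by finitely generated free modules. By Theorem~\ref{cohomology}(2), the
Cartan--Leray spectral sequences of $Y^\an_C\to X_C$ with finite $p$-power
coefficients therefore consist of finite groups. Passing to the limit gives a
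multiplicative $G_K$-equivariant spectral sequence
\[
E_2^{j,m}=H^j(\Delta,H^m(Y_C,\Q_p))\Longrightarrow H^{j+m}(X_C,\Q_p).
\]
For $i\leq k$, the summand $H^j(\Delta,\bigwedge^iM_\Q^\vee)\otimes\Q_p(-i)$ of row
$i$ supports no differential, because the lower rows involve only the characters
$\Q_p(-i')$ with $i'<i$. In case (II) the class $c_1(\cO(1))$ supports none either,
because $\cO(1)$ is $\Delta$-equivariant and descends to $X$. By multiplicativity,
all differentials leaving total degree $\leq k$ vanish.

Thus, for $m\leq k$, the representation $H^m(X_C,\Q_p)$ has a filtration with
graded pieces
\[
H^j(\Delta,\textstyle\bigwedge^iM_\Q^\vee)\otimes\Q_p(-i-e),\qquad i+j+2e=m,
\]
again with $e=0$ in case (I). By Theorem~\ref{cohomology}(1), such a piece
contributes its dimension to $h^{i+e,j+e}(X)$. Lemma~\ref{group} completes the
proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(2) and (3)]
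Let $R$ be any homogeneous polynomial of degree $k\geq2$ with non-negative integer
coefficients. There are rigid varieties $X_R$ and $X'_R$ with
\[
h_{X_R}\equiv1+y+R,\qquad h_{X'_R}\equiv J+R
\]
modulo terms of degree $>k$. This follows from Propositions~\ref{blocks}
and~\ref{hodge}, unless $k=2$ and $R$ has a term $a\,xy$. In that case we realize
$R-a\,xy$ and take the product with $(\PP^1)^a$. The varieties $X_R$ prove (2).

For (3), let $X_1$ be the product of a curve of genus $a^{1,0}$ with
$a^{0,1}-a^{1,0}$ copies of a variety from (2). It has the required Hodge numbers
in degree one. Consider
\[
X=X_1\times X'_{R_2}\times\dots\times X'_{R_N},
\]
where $R_k$ is homogeneous of degree $k$ and is still to be chosen. Write
$h_{X'_{R_k}}=Jf_k$, so that $f_k=1+R_k$ up to terms of degree $>k$. By the
K\"unneth formula,
\[
h_X=J^{N-1}h_{X_1}f_2\cdots f_N .
\]
Its part of degree one is that of $h_{X_1}$. For $2\leq k\leq N$, its part of
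degree $k$ is $R_k+B_k$, where $B_k$ is the degree $k$ part of
$J^{N-1}h_{X_1}f_2\cdots f_{k-1}$. So $B_k$ depends only on $N$ and the earlier
factors. Choose successively
\[
R_k=\sum_{i+j=k}(a^{i,j}+c_k)x^iy^j-B_k,
\]
where $c_k$ is any integer large enough to make all coefficients non-negative. This
proves (3).
\end{proof}

\section{Examples}

\begin{example}
Take $R=x^k$ in case (I), with $k\geq2$. Then $H^1_\et(X_C,\Q_p)=\Q_p$, the groups
$H^m_\et(X_C,\Q_p)$ vanish for $1<m<k$, and
\[
H^k_\et(X_C,\Q_p)=\Q_p(-k).
\]
So the de Rham cohomology of $X$ in degree $k$ is spanned by a single holomorphic
$k$-form. Theorem~\ref{main}(1) excludes this for $k=1$.
\end{example}

\begin{example}
If one does not need exact control of a whole degree, much smaller examples are
available. For any algebra $A$, form $\mathbb T$ and $\Gamma$ from a lattice in $A$
itself. The proof of Proposition~\ref{hodge}, with $\Pi$ trivial and
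$\widetilde W$ a point, gives
\[
h^{i,j}(\mathbb T^\an/\Gamma)=\dim H^{i,j}(A)\qquad\text{for all }i,j.
\]
The block of type $(0,1)$ yields a Kodaira surface, with $h^{1,0}=1$ and
$h^{0,1}=2$.

Now take a basis $a_1,b_1,a_2,b_2,c$ of weights $1,1,1,1,2$, with
\[
dx_c=\sum_{l=1}^2(y_{a_l}x_{b_l}-y_{b_l}x_{a_l}).
\]
The cocycles of bidegree $(2,0)$ or $(0,2)$ are exactly the cochains not involving
$x_c$ or $y_c$. The only coboundaries among them are the multiples of $dy_c$. We
obtain a fivefold with $h^{2,0}=6$ and $h^{0,2}=5$. Its asymmetry in degree two has
the sign opposite to the one allowed in degree one.
\end{example}

\end{document}
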